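\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\centerline{COMPACT OPERATORS ON HILBERT SPACE}
\centerline{AND LIPSCHITZ ISOMORPHISMS}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{Abstract}
\medskip

We prove that the space $K(\ell_2)$ of compact operators on Hilbert space is
determined by its metric: a Banach space which is Lipschitz isomorphic to it
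is linearly isomorphic to it. The same holds for $c_0\oplus\ell_2$. The main
step is that being isomorphic to a complemented subspace of $K(\ell_2)$ is a
Lipschitz invariant. This follows from a linear criterion involving the dual
space and an equivalent norm, whose assumptions are checked by variational
arguments.

\section{Introduction}

A Banach space is said to be determined by its Lipschitz structure if every
Banach space which is Lipschitz isomorphic to it is linearly isomorphic to
it. For a long time it was conceivable that all separable spaces have this
property. Counterexamples have recently been given in [O1], [O2] and [T], and
the question must therefore be decided for each classical space separately.
Two methods are available (see [B-L] and [Ba-L]). The first one is
differentiation, which Heinrich and Mankiewicz [H-M] combined with
Pe\l czy\'nski's decomposition method. It requires the Radon-Nikod\'ym
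property, and it applies for instance to $\ell_p$, $L_p$ and the Schatten
classes $S_p$ for $1<p<\infty$. The second one is the renorming method by
which Godefroy, Kalton and Lancien [G-K-L1] settled the case of $c_0$. It
relies on a flatness property of the norm which only subspaces of $c_0$ can
have.

The space $\K=K(\ell_2)$, which is the non commutative counterpart of $c_0$,
contains both $c_0$ and $\ell_2$, and so it escapes both methods. To our
knowledge the question was open for $\K$, and even for $c_0\oplus\ell_2$. We
show in this paper that these two spaces are determined by their Lipschitz
structure. The norm of $\K$ is flat only modulo finitely many rows and
columns. These span an infinite dimensional Hilbert space, which the Gorelik
principle used in [G-K-L1] cannot remove, and this is the main difficulty.

\medskip
The paper is organized as follows. In section 2 we state the main results
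(Theorems 2.1 and 2.2), and we prove a linear criterion for a space $Y$ to be
isomorphic to a complemented subspace of $\K$ (Theorem 2.4). It asks that
$Y^*$ be complemented in the trace class, and that the dual norm grow
linearly along certain weak$^*$ null sequences. It is a non commutative
relative of the theorem of Godefroy and Li [G-L] on $\mathcal L^\infty$
spaces which are $M$-ideals in their biduals.

Section 3 contains the non linear arguments. The first assumption of the
criterion is obtained by blowing up the Lipschitz isomorphism near segments
where a generic functional has almost maximal slope (Proposition 3.2). For the
second one (Proposition 3.3) we use the equivalent norm introduced in
[G-K-L1]. Rows and columns are controlled by averaging over cubes of large
dimension, and then by a midpoint argument for maps into Hilbert space.

In section 4 we show that a complemented subspace of $\K$ which is Lipschitz
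isomorphic to $\K$ contains a complemented copy of $\K$, and Theorem 2.2
follows. The linear techniques of that section go back to Arazy [Ar].
Section 5 deals with $c_0\oplus\ell_2$.

\medskip
{\sl Notation}: All spaces are real, $B_X$ is the closed unit ball of $X$, and
``isomorphic'' means linearly isomorphic. A Lipschitz isomorphism is a
Lipschitz bijection with a Lipschitz inverse. If $\HH$ is a Hilbert space,
$B(\HH)$ is the dual of the trace class $S_1(\HH)$ for the pairing
$\la\nu,x\ra={\rm tr}(\nu^tx)$, where $\nu^t$ is the transpose of $\nu$. Rank
one operators are written so that
$\la\xi\otimes\eta,x\ra=\la x\eta,\xi\ra$. Projections in $\HH$ are
orthogonal, and $p^\perp=I-p$. If $p$ has finite rank, we define a Hilbertian
seminorm on $B(\HH)$ by
$$|x|_p=(\|px\|_2^2+\|xp\|_2^2)^{1/2},$$
where $\|\ \|_2$ is the Hilbert-Schmidt norm. Note that
$\|x-p^\perp xp^\perp\|\le2|x|_p$.

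We let $H=\ell_2$, with basis $(e_i)$, $S_1=S_1(H)$ and
$e_{ij}=e_i\otimes e_j$. We denote by $p_k$ the projection onto
${\rm span}(e_1,\dots,e_k)$, in $H$ or in a larger Hilbert space, and we write
$|x|_k$ for $|x|_{p_k}$. A sequence $(x_n)$ in $B(H)$ is {\sl strong$^*$ null}
if it is bounded and $|x_n|_k\to0$ for every $k$. Since a block diagonal
operator has the norm of its largest block, for every $h\in B_\K$ and
$\eta>0$ there are $k$ and $\delta>0$ such that
\begin{equation}\label{flat}
\|h+z\|\le1+\eta\quad\text{whenever }\|z\|\le1\text{ and }|z|_k\le\delta.
\end{equation}

\section{MAIN RESULTS AND A LINEAR CRITERION}

Our two main statements are the following.

\begin{Thm} A Banach space which is Lipschitz isomorphic to a complemented
subspace of $\K$ is linearly isomorphic to a complemented subspace of $\K$.
\end{Thm}

\begin{Thm} Every Banach space which is Lipschitz isomorphic to $\K$ is
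linearly isomorphic to $\K$.
\end{Thm}

They will be proved at the end of sections 3 and 4 respectively. We start
with the linear part of the proof of Theorem 2.1.

\begin{Def} Let $\alpha>0$. A bounded sequence $(\sigma_n)$ in $Y^*$ is
{\sl $\alpha$-singular} if for every finite set $A$ of integers there are
vectors $(w_n)_{n\in A}$ in $Y$ such that $\sigma_n(w_n)\ge\alpha$ for
$n\in A$ and $\|\sum_{n\in A}a_nw_n\|\le\max|a_n|$ for all scalars $(a_n)$.

Let $c>0$. The norm of $Y$ is {\sl $c$-additive} if
$$\liminf\|y^*+\sigma_n\|\ge\|y^*\|+c\alpha$$
for every $y^*\in Y^*$, every $\alpha>0$ and every weak$^*$ null
$\alpha$-singular sequence $(\sigma_n)$.
\end{Def}

\begin{Thm} Let $Y$ be a separable Banach space whose norm is $c$-additive for
some $c>0$. If $Y^*$ is isomorphic to a complemented subspace of $S_1$, then
$Y$ is isomorphic to a complemented subspace of $\K$.
\end{Thm}

We will often need the following special case of Akemann's criterion [Ak].

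\begin{Lem} Let $W\subset S_1(\HH)$ be relatively weakly compact and let
$\eps>0$. There is a finite rank projection $p$ such that
$\|p^\perp\nu p^\perp\|_1\le\eps$ for all $\nu\in W$. Consequently, every
weak$^*$ continuous operator $T$ on $B(H)$ preserves strong$^*$ null
sequences.
\end{Lem}

\begin{proof} Otherwise we find inductively $\nu_n\in W$, mutually orthogonal
finite rank projections $r_n$ and contractions $x_n=r_nx_nr_n$ with
$\la\nu_n,x_n\ra>\eps$. The operator $\nu\mapsto(\la\nu,x_n\ra)_n$ from
$S_1(\HH)$ to $\ell_1$ then maps $W$ onto a set which is not relatively
compact, against Schur's theorem.

It follows that strong$^*$ null sequences tend to $0$ uniformly on weakly
compact subsets of $S_1$. For the last assertion, apply this to the images of
$\xi\otimes B_H$ and $B_H\otimes\xi$ under the preadjoint of $T$.
\end{proof}

Until the end of this section $Y$ is as in Theorem 2.4. We fix operators
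$\Lambda:Y^*\to S_1$ and $R:S_1\to Y^*$ with $R\Lambda=Id$. Then
$J=R^*:Y^{**}\to B(H)$ and $\Pi=\Lambda^*:B(H)\to Y^{**}$ are weak$^*$
continuous, and $\Pi J=Id$. In particular, if $(Jz_n)$ is strong$^*$ null, then
$(z_n)$ is weak$^*$ null in $Y^{**}$. We set
$\gamma=c/(4\|\Pi\|\,\|J\|)$.

\begin{Lem} If $y\in Y$, $(z_n)\subset Y$ and $(Jz_n)$ is strong$^*$ null, then
$$\limsup\|y+z_n\|\le\max(\|y\|,\gamma^{-1}\sup\|z_n\|).$$
\end{Lem}

\begin{proof} Assume that $\|y\|\le1$ and $\|z_n\|\le\gamma$. Pick
$y_n^*\in B_{Y^*}$ norming $y+z_n$. Passing to a subsequence, we may assume
that $y_n^*=y^*+\sigma_n$ with $(\sigma_n)$ weak$^*$ null, and that
$\beta=\lim\sigma_n(z_n)$ exists. Then $\lim\|y+z_n\|=y^*(y)+\beta$, and we may
assume that $\beta>0$.

Since $\la\Lambda\sigma_n,Jz_n\ra\to\beta$ and $(Jz_n)$ is strong$^*$ null, a
gliding hump gives a further subsequence and mutually orthogonal finite rank
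projections $r_n$ with $\la\Lambda\sigma_n,r_n(Jz_n)r_n\ra\ge\beta/2$. The
elements $\zeta_n=\Pi(r_n(Jz_n)r_n)$ of $Y^{**}$ satisfy
$$\zeta_n(\sigma_n)\ge\beta/2,\qquad
\Big\|\sum a_n\zeta_n\Big\|\le\frac c4\max|a_n|.$$
By local reflexivity, with constant $2$, the sequence $(\sigma_n)$ is
$(\beta/c)$-singular. Hence $1\ge\|y^*\|+\beta\ge y^*(y)+\beta$.
\end{proof}

\begin{Lem} There are operators $G:Y\to B(H)$ and $A:\K\to Y$ such that
$A^{**}Gy=y$ for all $y\in Y$.
\end{Lem}

\begin{proof} For $x\in B(H)$, let $T_mx=p_mxp_m$ and
$C_mx=p_mxp_m+p_m^\perp xp_m^\perp$. There are operators
$\Pi_m:B(H)\to Y$ such that
\begin{equation}\label{pim}
\Pi_m=\Pi_mT_m,\quad\|\Pi_m\|\le2\|\Pi\|,\quad
|J(\Pi_mx-\Pi T_mx)|_m\le\|x\|/m.
\end{equation}
Indeed, by local reflexivity the finite rank operator $\Pi T_m$ is a pointwise
weak$^*$ limit of $Y$-valued operators having the first two properties. The
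map $z\mapsto(p_mJz,(Jz)p_m)$ is weak$^*$ to weak continuous from $Y^{**}$ to a
Hilbert space, so a convex combination has the third property too.

Let $m<m'$, $r=p_{m'}-p_m$ and $\|x\|\le1$. We have
$(T_{m'}-T_m)C_mx=rxr$, which is strong$^*$ null along any sequence of such
triples $(m,m',x)$ with $m\to\infty$. By Lemma 2.5 applied to $J\Pi$, and by
\eqref{pim}, so is $J(\Pi_{m'}-\Pi_m)C_mx$. Let
$M=4\|\Pi\|\max(1,\gamma^{-1})$. Lemma 2.6 now shows that if
$\mathcal C\subset Y$ is compact and $\eps>0$, then for $m$ large enough
\begin{equation}\label{step}
\|y+(\Pi_{m'}-\Pi_m)C_mx\|\le\max(\|y\|,M)+\eps
\end{equation}
for all $y\in\mathcal C$, $m'>m$ and $\|x\|\le1$.

Put $m_0=0$, $\Pi_0=0$ and $C_0=Id$. We define $m_1<m_2<\cdots$ and
$$D_n=(\Pi_{m_n}-\Pi_{m_{n-1}})C_{m_{n-1}}$$
inductively, choosing $m_n$ so that \eqref{step} holds with $m=m_n$,
$\eps=2^{-n}$ and $\mathcal C=\{\sum_{i<n}D_ix_i;\ \|x_i\|\le1\}$. Adding
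separately the terms of even and of odd index, we get
$$\Big\|\sum_nD_nx_n\Big\|\le2(M+1)\max\|x_n\|$$
for finite sums. Hence $\sum_n\|D_n^*y^*\|_1\le2(M+1)\|y^*\|$, and the formula
$$A(x,(x_n))=\Pi x-\sum_nD_nx+\sum_nD_nx_n$$
defines an operator from $\K\oplus_\infty c_0(\K)$ to $Y^{**}$. The first
series converges weak$^*$ and the second one converges in norm. If
$x=T_{m_N}x$, then $C_{m_{n-1}}x=x$ for $n>N$, and by \eqref{pim} we have
$\sum_{n>N}D_nx=\Pi x-\Pi_{m_N}x$. It follows that $A$ takes its values in $Y$.
Moreover
$$A^*y^*=\Big(\Lambda y^*-\sum_nD_n^*y^*,\ (D_n^*y^*)_n\Big),$$
so that $A^{**}Gy=y$ if $Gy=(Jy,(Jy,Jy,\dots))$. Finally
$\K\oplus_\infty c_0(\K)$ is the block diagonal part of
$K(H\oplus H\oplus\cdots)\equiv\K$, and we compose $A$ with the projection onto
that part.
\end{proof}

\begin{proof}[Proof of Theorem 2.4] We modify $G$ so as to make it
$\K$-valued, by means of a quasicentral approximate unit as in [Arv].

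The finite rank operators $AT_mG$ tend to $Id_Y$ in the weak operator topology.
Suitable convex combinations $S_n$ of them tend to $Id_Y$ strongly. Let
$S_0=0$, and let $E_n$ be the sum of the ranges of $S_1,\dots,S_{n+1}$. Fix
$0<\eps_n\le2^{-n}$ with $\sum\eps_n\|S_n-S_{n-1}\|<1$. For $y\in Y$, the
sequence $p_kGy-(Gy)p_k$ is weakly null in $\K$, and $A(p_kGy)\to y$ weakly. By
Mazur's theorem there are integers $k_0<k_1<\cdots$ and
$u_n\in{\rm conv}\{p_k;\ k_{n-1}<k\le k_n\}$ such that for $y\in E_n$,
$$\|u_nGy-(Gy)u_n\|\le\eps_n\|y\|,\qquad\|A(u_nGy)-y\|\le\eps_n\|y\|.$$
Let $u_0=0$, $d_n=u_{n+1}-u_n$ and $d_n'=u_{n+2}-u_{n-1}$. Since
$u_mu_n=u_n$ for $m>n$, we have $d_nd_n'=d_n$, and $d_nd_m=d_n'd_m'=0$ when
$|m-n|\ge4$.

Fix $y\in Y$ and $0\le M<N$, and put $y_n=(S_n-S_M)y\in E_{n-1}$ for $n>M$.
Then
$$\sum_{n=M+1}^Nu_nG(S_n-S_{n-1})y=u_NGy_N-\sum_{n=M+1}^{N-1}d_nGy_n.$$
Replacing $d_nGy_n$ by $d_n(Gy_n)d_n'$ produces an error of at most
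$2^{2-n}\|y_n\|$, and the new sum splits into four block diagonal sums. So the
above expression has norm at most $(5\|G\|+4)\sup_{n>M}\|y_n\|$. Therefore
$$G'y=\sum_{n\ge1}u_nG(S_n-S_{n-1})y$$
converges in norm and defines a bounded operator $G':Y\to\K$. As
$\|AG'-Id_Y\|<1$, the identity of $Y$ factors through $\K$.
\end{proof}

\section{NON LINEAR RESULTS}

In this section $P$ is a bounded projection from $\K$ onto a subspace
$X\neq\{0\}$, $V$ is a Lipschitz isomorphism from $X$ onto a Banach space $Y$,
and $U=V^{-1}$. As in ([G-K-L1], proof of Theorem 2.1), we give $Y$ the
equivalent norm whose dual norm is the weak$^*$ lower semicontinuous function
$$\|y^*\|=\Lip(y^*\circ V).$$
Then $V$ is $1$-Lipschitz, and we let $L=\Lip(U)\ge1$. A {\sl rescaling} of
$V$ is a map $x\mapsto(V(x_0+rx)-V(x_0))/r$ with $r>0$. It vanishes at $0$, and
it defines the same norm on $Y$ and the same constant $L$.

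The space $\K$ is asymptotically uniformly smooth. Indeed, if $h=p_khp_k$,
$\|h\|\le1$, $p_kzp_k=0$ and $\|z\|\le\theta\le1/2$, then $\|h+z\|$ is at most
the norm of the matrix
$\left(\begin{smallmatrix}1&\theta\\ \theta&\theta\end{smallmatrix}\right)$,
hence at most $1+2\theta^2$. The property passes to the subspace $X$. Having
such an equivalent norm is a Lipschitz invariant ([G-K-L2]; see also [D-L],
Theorem 6.3), and a separable space with such a norm has a separable dual
([J-L-P-S]). Thus $Y^*$ is separable, and there are an equivalent norm
$\|\ \|'\ge\|\ \|$ on $Y$ and a nondecreasing function $\rho\ge0$ with
$\rho(\theta)=o(\theta)$ at $0$, such that
\begin{equation}\label{aus}
\limsup\|e+\theta u_n\|'\le1+\rho(\theta)
\end{equation}
whenever $\|e\|'\le1$, $\|u_n\|\le2$ and $(u_n)$ is weakly null.

For $y^*\in Y^*$ and $h\in X$ we define
$$N(y^*,h)=\sup\Big\{\frac{y^*(V(x+t(h+b))-V(x))}t;\ x\in X,\ t>0,\
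b\in B_X\Big\}.$$
This function is Lipschitz on bounded sets and it is unchanged by rescaling.
It is convex in $y^*$. It is also convex in $h$, since the supremum over $x$
and $t$ is a sublinear function of $h+b$. Note that $N(y^*,0)=\|y^*\|$. Our
first lemma is a variant of a classical argument on directions of maximal
slope (see [B-J-L-P-S], section 2).

\begin{Lem} Suppose that $N(y^*,\cdot)$ is Fr\'echet differentiable at $h$,
with derivative $\mu\in X^*$. Then there are rescalings $V_j$ of $V$ such that
$y^*\circ V_j\to\mu$ uniformly on bounded sets, and
$N(y^*,h)=\mu(h)+\|\mu\|$.
\end{Lem}

\begin{proof} Let $N=N(y^*,h)$ and $\eps>0$. Choose $s\in(0,1)$ such that
$N(y^*,h+u)\le N+\mu(u)+\eps s$ for $\|u\|\le s$. There are $b\in B_X$ and a
rescaling $W$ such that $f=y^*\circ W$ satisfies
$f(h+b)-f(-h-b)\ge2N-\eps s$. For $\|u\|\le s$ we have
$$f(u)-f(-h-b)\le N(y^*,h+u),\qquad f(h+b)-f(u)\le N(y^*,h-u).$$
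Hence $f(u)-f(-h-b)-N-\mu(u)\in[-2\eps s,\eps s]$. Since $f(0)=0$, we get
$|f-\mu|\le3\eps s$ on $sB_X$. After a further rescaling by $r=s\sqrt\eps$, the
error is at most $3\sqrt\eps$ on $\eps^{-1/2}B_X$. This proves the first
assertion, which implies that $N\ge\mu(h)+\|\mu\|$.

For the converse, let $t=s/(\|h\|+1)$ and $u=t(h+b)$. Since
$f(0)-f(-h-b)\le N$ and $f(h+b)-f(u)\le(1-t)N$, we have $f(u)\ge tN-\eps s$.
Thus $\mu(h+b)\ge N-4\eps(\|h\|+1)$.
\end{proof}

Since $X^*$ is separable, Asplund's theorem provides a dense set of points $h$
to which Lemma 3.1 applies. Taking such a point close to $0$, we obtain:

\smallskip\noindent
$(*)$ {\sl For $y^*\in Y^*$ and $\eta>0$ there are $\mu\in X^*$ and
$h\in B_X$ such that $\mu(h)>\|y^*\|-\eta$, and rescalings $V_j$ such that
$y^*\circ V_j\to\mu$ uniformly on bounded sets.}

\medskip
We fix a free ultrafilter $\UU$ on the integers. Let $\HH=H_\UU\supset H$ be
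the ultrapower of $H$, and let $q$ be the projection of $\HH$ onto the
orthogonal complement of $H$. A bounded sequence $\x=(x_j)$ in $\K$ defines an
operator $\hat\x\in B(\HH)$, with $|\hat\x|_k=\lim_\UU|x_j|_k$. We write
$\|\x\|=\sup\|x_j\|$.

\begin{Prop} There are operators $J:Y\to B(\HH)$ and
$\Lambda:Y^*\to S_1(\HH)$ such that for all $y\in Y$:

\noindent (i) $\la\Lambda y^*,Jy\ra=y^*(y)$ for all $y^*\in Y^*$;

\noindent (ii) $q(Jy)q=0$;

\noindent (iii) there are sequences $\x^1,\x^2,\dots$ of elements of $X$ such
that $\|\x^n\|\le L\|y\|$ and $\lim_n|\hat\x^n-Jy|_k=0$ for every $k$.

\noindent In particular, $Y^*$ is isomorphic to a complemented subspace of
$S_1$.
\end{Prop}

\begin{proof} {\sl Step 1: a generic blow-up.} Consider the set of pairs
$(y^*,h)$ such that $N(y^*,\cdot)$ is Fr\'echet differentiable at $h$, and the
set of pairs such that $N(\cdot,h)$ is G\^ateaux differentiable at $y^*$. Both
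are $G_\delta$ subsets of $Y^*\times X$, by the usual criteria in terms of
second differences and the separability of $Y^*$. They are dense, by the
theorems of Asplund and Mazur. We fix a pair $(y_0^*,h)$ in their intersection,
and we take $\mu$ and $(V_j)$ as in Lemma 3.1. Let $N=N(y_0^*,h)$.

We claim that for $z^*\in Y^*$ and $\eps>0$ there are $k$ and $C$ such that for
all bounded sequences $(x_j)$ and $(z_j)$ in $X$,
\begin{equation}\label{tight0}
\lim_\UU|z^*(V_j(x_j+z_j)-V_j(x_j))|\le5\eps\sup\|z_j\|+C\lim_\UU|z_j|_k.
\end{equation}
Choose $s>0$, and then $b\in B_X$, such that
$$N(y_0^*+sz^*,h)+N(y_0^*-sz^*,h)\le2N+s\eps,\qquad\mu(h+b)\ge N-s\eps.$$
Let $\eta>0$ satisfy $\eta\|y_0^*+sz^*\|\le s\eps$. By \eqref{flat}, and since
$\mu$ is given by an element of $S_1$, there are $k$ and $\delta>0$ such that
$\|b+z\|\le1+\eta$ and $|\mu(z)|\le s\eps$ when $z\in B_X$ and
$|z|_k\le\delta$. Let $\tau=\sup\|z_j\|>0$, and let $j$ be such that
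$|z_j|_k\le\delta\tau$. With $x_j'=x_j-\tau(h+b)$, we have
\begin{align*}
(y_0^*+sz^*)(V_j(x_j+z_j)-V_j(x_j'))&\le\tau N(y_0^*+sz^*,h)+\tau s\eps,\\
(y_0^*-sz^*)(V_j(x_j)-V_j(x_j'))&\le\tau N(y_0^*-sz^*,h).
\end{align*}
We add these inequalities and use $y_0^*\circ V_j\to\mu$. This gives
$$2\tau\mu(h+b)+\mu(z_j)+sz^*(V_j(x_j+z_j)-V_j(x_j))\le2\tau(N+s\eps)+o(1),$$
whence $z^*(V_j(x_j+z_j)-V_j(x_j))\le5\eps\tau+o(1)$. Exchanging the points
$x_j$ and $x_j+z_j$ gives the same bound for the opposite quantity. The indices
with $|z_j|_k>\delta\tau$ are handled by taking $C=\|z^*\|/\delta$, and
\eqref{tight0} is proved.

\smallskip
{\sl Step 2: the limit map.} For a bounded sequence $\x$ in $\K$, let
$g(\x)=w^*\text{-}\lim_\UU V_j(Px_j)\in Y^{**}$. For all $k$ and $\eps>0$ there
is $l$ such that $|Px|_k\le\eps\|x\|+l|x|_l$ on $\K$. Otherwise we would find a
strong$^*$ null sequence contradicting Lemma 2.5 for $P^{**}$. So by
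\eqref{tight0}, for $z^*\in Y^*$ and $\eps>0$ there are $k$ and $C$ such that
\begin{equation}\label{tight1}
|\la g(\x)-g(\x'),z^*\ra|\le\eps\|\x-\x'\|+C|\hat\x-\hat\x'|_k.
\end{equation}

Say that a uniformly bounded family $(\x^n)$ approximates $a\in B(\HH)$ if
$|\hat\x^n-a|_k\to0$ for all $k$. Every $a$ has an approximating family with
$\|\x^n\|\le\|a\|$. Indeed $|rar-a|_n=0$ for some finite rank projection $r$,
and $rar$ can be lifted by representing an orthonormal basis of $r\HH$ by
orthonormal systems of $H$. By \eqref{tight1}, $g(\x^n)$ has a weak$^*$ limit
$\hat g(a)$, which does not depend on the approximating family. In particular
$\hat g(\hat\x)=g(\x)$.

Call a Lipschitz map $\Phi:B(\HH)\to Y^{**}$ {\sl tight} if for all $z^*$ and
$\eps>0$ there are $k$ and $C$ such that for all $a$ and $a'$,
$$|\la\Phi(a)-\Phi(a'),z^*\ra|\le\eps\|a-a'\|+C|a-a'|_k.$$
Approximating $a$ by the sum of approximating families for $a'$ and for
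$a-a'$, we see that $\hat g$ is $\|P\|$-Lipschitz and tight. Let
$f(y)=\hat\x$, where $x_j=V_j^{-1}(y)$. Then $f:Y\to B(\HH)$ is $L$-Lipschitz,
and $\hat g(f(y))=y$.

\smallskip
{\sl Step 3: linearization.} The maps $y\mapsto(p_kf(y),f(y)p_k)$ are Lipschitz
from a separable space to Hilbert spaces. Hence they have a common point $y_0$
of G\^ateaux differentiability ([B-L], Theorem 6.42). Put
$f_n(y)=n(f(y_0+y/n)-f(y_0))$. If $a$ is a weak$^*$ cluster point of
$(f_n(y))$, we let $Jy=a-qaq$. This is the only operator which satisfies (ii)
and $\lim_n|f_n(y)-Jy|_k=0$ for all $k$. Thus $J$ is linear, $\|J\|\le2L$, and
(iii) holds. The map
$$\Phi(a)=w^*\text{-}\lim_{n,\UU}\ n\big(\hat g(f(y_0)+a/n)-y_0\big)$$
is tight. Indeed each of the maps under the limit is tight, with the same
constants as $\hat g$. The $n$-th one sends $f_n(y)$ to $y$, and therefore
$\Phi(Jy)=y$.

We now average as in [Li]. Let $\mathfrak m$ and $\mathfrak m'$ be invariant
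means on the additive groups $Y$ and $B(\HH)$, acting in the weak$^*$ sense on
bounded $Y^{**}$-valued functions. Set
$$\Phi_1(a)=\mathfrak m_y[\Phi(a+Jy)-y],\qquad
\Pi(a)=\mathfrak m'_b[\Phi_1(b+a)-\Phi_1(b)].$$
Both maps are tight, and $\Phi_1(a+Jy)=\Phi_1(a)+y$. So $\Pi Jy=y$, and $\Pi$ is
additive and Lipschitz, hence linear. By tightness, the functional
$a\mapsto\la\Pi a,z^*\ra$ is the norm limit of the functionals
$a\mapsto\la\Pi(a-p_k^\perp ap_k^\perp),z^*\ra$. These are dominated by
multiples of $|\ |_k$, so they are given by finite rank operators. Hence the
limit is given by some $\Lambda z^*\in S_1(\HH)$, and (i) holds.

Finally, the separable space $\Lambda(Y^*)$ is contained in $S_1(\HH_0)$ for a
separable subspace $\HH_0$ of $\HH$, and $J^*\Lambda=Id$.
\end{proof}

We come to the other assumption of Theorem 2.4.

\begin{Prop} The norm of $Y$ is $(4L^2)^{-1}$-additive.
\end{Prop}

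We fix a weak$^*$ null $\alpha$-singular sequence $(\sigma_n)$ in $Y^*$. We look
for displacements in $X$ which increase $\sigma_n\circ V$ and almost preserve
the first rows and columns. They are found in the proof of the next lemma, but
at base points which depend on $n$. The lemma after it provides a base point
which does not.

\begin{Lem} For every $y\in B_Y$ there is a weakly null sequence $(v_n)$ such
that $y+v_n\in B_Y$ and $\liminf|\sigma_n(v_n)|\ge\alpha/(2L)$.
\end{Lem}

\begin{proof} Let $Y_0$ be a proper closed subspace of finite codimension,
$Q:Y\to Y/Y_0$ the quotient map, and $\eta>0$. Let $D_n$ be the convex set of
all $y'\in B_Y$ for which there is $w\in Y$ with
$$\|y'+w\|\le1+\eta,\qquad\|Qw\|\le\eta,\qquad\sigma_n(w)\ge\alpha/L.$$
We claim that if $\|y^*\|=1$, then $\sup_{D_n}y^*\ge1-\eta$ for all but
finitely many $n$.

By $(*)$, after rescaling, we have $V(0)=0$, $|y^*\circ V-\mu|\le\eta/4$ on
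$2B_X$, and $\mu(h)\ge1-\eta/2$ for some $h\in B_X$. Take $k$ and
$\delta\le\eta$ as in \eqref{flat}. We put on $Y/Y_0$ a Euclidean norm which
dominates the quotient norm. Then $F(u)=(p_kU(u),U(u)p_k,Qu)$ is a map from $Y$
to a Hilbert space, with some Lipschitz constant $C$. Let $A$ be any finite set
with $|A|\ge C^2/\delta^2$, and let $(w_n)_{n\in A}$ be as in Definition 2.3.
The map
$$\Psi(s)=F\Big(L^{-1}\sum_{n\in A}s_nw_n\Big),\qquad s\in[0,1]^A,$$
is $C$-Lipschitz for the supremum norm. Averaging
$\|\sum\pm\partial_n\Psi\|^2$ over the signs gives
$\sum_n\|\partial_n\Psi\|^2\le C^2$ almost everywhere. So
$\int\|\partial_n\Psi\|\le\delta$ for some $n\in A$. By Fubini's theorem there
is $u\in L^{-1}B_Y$ such that $\|F(u+w)-F(u)\|\le\delta$, where $w=w_n/L$.

Let $x=U(u)$ and $z=U(u+w)-x$. Then $x,z\in B_X$, $|z|_k\le\delta$ and
$\|Qw\|\le\eta$. The vector $y'=V(x)-V(x-h)$ belongs to $B_Y$, it satisfies
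$y^*(y')\ge1-\eta$, and
$$\|y'+w\|=\|V(x+z)-V(x-h)\|\le\|h+z\|\le1+\eta.$$
Thus every large enough set $A$ contains an index $n$ with
$\sup_{D_n}y^*\ge1-\eta$, which proves the claim.

Using a finite net, we see that for $n$ large, $\sup_{D_n}y^*\ge1-2\eta$ for
all norm one $y^*\in Y_0^\perp$. By the Hahn-Banach theorem,
${\rm dist}(Qy,QD_n)\le2\eta$. Since $Y^*$ is separable, a diagonal argument
over $Y_0$ and $\eta$ now gives two sequences $(y_n')$ and $(y_n'')$ in $B_Y$
which tend weakly to $y$ and satisfy
$\liminf\sigma_n(y_n''-y_n')\ge\alpha/L$. We take for $v_n$ the one of
$y_n'-y$ and $y_n''-y$ at which $|\sigma_n|$ is larger.
\end{proof}

\begin{Lem} Let $C,\delta>0$. There is $R\ge1$ with the following property. For
every $C$-Lipschitz map $F$ from $Y$ to a Hilbert space, there are
$m\in RB_Y$, $\tau\in[R^{-1},R]$ and a weakly null sequence $(v_n)$ in $2B_Y$
such that
$$\liminf\sigma_n(v_n)\ge\frac\alpha{2L},\qquad
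\limsup\|F(m+\tau v_n)-F(m)\|\le\delta\tau.$$
\end{Lem}

\begin{proof} Let $B'$ be the unit ball of $\|\ \|'$, and let $[\ ]$ be the
gauge of $B_Y+B'$, so that $[y]\le\|y\|\le2[y]$. Choose $\theta\in(0,1/4]$, and
then $\eta>0$, so small that
$$\eps=\frac{2C\rho(4\theta)+2\eta}\theta\quad\text{satisfies}\quad
32C\eps\le\delta^2.$$
The numbers
$$M_j=\sup\Big\{\frac{\|F(b)-F(a)\|}{\max([b-a],\theta^j)};\
a,b\in4^jB_Y\Big\}\qquad(j\ge0)$$
increase with $j$ and are at most $2C$. So there is $j\le2C/\eta$ such that
$M=M_{j+1}\le M_j+\eta$. Pick $a,b\in4^jB_Y$ and
$\ell\in[\theta^j,3\cdot4^j]$ with $[b-a]<\ell$, and a unit vector $\xi$, such
that $\phi=\la F(\cdot),\xi\ra$ satisfies
\begin{equation}\label{ext}
\phi(b)-\phi(a)\ge(M-2\eta)\ell.
\end{equation}
Let $m=(a+b)/2$, $\tau=\theta\ell$ and $e=(b-a)/\ell$. The required bounds on
$m$ and $\tau$ hold with $R=\theta^{-1-2C/\eta}$. Write $e=y+e'$ with
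$y\in B_Y$ and $e'\in B'$, and let $(v_n)$ be given by Lemma 3.4 for $y$. Then
$[e+v_n]\le1$.

Consider points $c_n=m+s\tau e+\tau u_n$, where $|s|\le1$ and $(u_n)$ is weakly
null in $2B_Y$. They lie in $4^{j+1}B_Y$. Let $\lambda=\ell/2+s\tau$. Both
$\lambda$ and $\ell-\lambda$ are at least $\ell/4\ge\tau\ge\theta^{j+1}$, and by
\eqref{aus},
$$\limsup[c_n-a]\le\lambda(1+\rho(4\theta)),\quad
\limsup[b-c_n]\le(\ell-\lambda)(1+\rho(4\theta)).$$
The definition of $M$ and \eqref{ext} then give
\begin{equation}\label{mid}
\limsup|\phi(c_n)-\phi(a)-M\lambda|\le\eps\tau.
\end{equation}
Now let $(c,c')$ be any of the four pairs
$$(m-\tau e,m),\quad(m-\tau e,m+\tau v_n),\quad(m,m+\tau e),\quad
(m-\tau v_n,m+\tau e),$$
and let $d_n=(F(c')-F(c))/\tau$. Since $[c'-c]\le\tau$, we have $\|d_n\|\le M$.
By \eqref{mid}, $\liminf\la d_n,\xi\ra\ge M-2\eps$. Hence
$$\limsup\|d_n-M\xi\|^2\le4M\eps\le\delta^2/4.$$
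Comparing the first two pairs, and then the last two, we obtain
$$\limsup\|F(m\pm\tau v_n)-F(m)\|\le\delta\tau$$
for both signs. It remains to replace each $v_n$ by $\pm v_n$ so that
$\sigma_n(v_n)\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition 3.3] Let $y^*\in Y^*$ and $\eta>0$. Take
$\mu$ and $h$ as in $(*)$, then $k$ and $\delta$ as in \eqref{flat}, and then
$R$ as in Lemma 3.5 with $C=\sqrt{2k}\,L$. Since $R$ does not depend on $F$, we
may now rescale $V$ so that $V(0)=0$ and $|y^*\circ V-\mu|\le\eta/R$ on
$3LRB_X$. We apply Lemma 3.5 to $F(u)=(p_kU(u),U(u)p_k)$, and we set
$$x=U(m),\quad t=2L\tau,\quad z_n=U(m+\tau v_n)-x,\quad y=V(x)-V(x-th).$$
Then $y^*(y)\ge t\mu(h)-2\eta/R\ge t(\|y^*\|-2\eta)$. Moreover $\|z_n\|\le t$,
and $|z_n|_k\le\delta t$ for $n$ large. For these $n$,
$$\|y+\tau v_n\|=\|V(x+z_n)-V(x-th)\|\le\|th+z_n\|\le(1+\eta)t.$$
Since $\sigma_n(y)\to0$ and $y^*(v_n)\to0$, testing $y^*+\sigma_n$ on
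$y+\tau v_n$ yields
$$(1+\eta)\liminf\|y^*+\sigma_n\|\ge\|y^*\|-2\eta+\frac\alpha{4L^2}.$$
We conclude by letting $\eta$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem 2.1] By Propositions 3.2 and 3.3, the space $Y$
satisfies the assumptions of Theorem 2.4.
\end{proof}

\section{FACTORIZATION OF THE IDENTITY OF $\K$}

To deduce Theorem 2.2 we need the following complement to Theorem 2.1.

\begin{Prop} Let $X$ be a complemented subspace of $\K$ which is Lipschitz
isomorphic to $\K$. Then $X$ contains a complemented subspace isomorphic to
$\K$.
\end{Prop}

Proposition 3.2 factors the identity of $\K$ through an enlargement of $X$, and
we have to come back to $X$ itself. This is done with three linear lemmas. The
first one is Bennett's double limit theorem [Be], and the second one is
essentially the diagonal argument of [Ar].

\begin{Lem} Let $T:\K\to B(H)$ be an operator and let
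$c_{ij}=\la e_{ij},Te_{ij}\ra$. If the two iterated limits of $(c_{ij})$ exist,
they are equal.
\end{Lem}

\begin{proof} Averaging $T$ over the changes of signs of rows and columns shows
that $(c_{ij})$ is a bounded Schur multiplier. Hence $c_{ij}=\la u_i,v_j\ra$ for
two bounded sequences in a Hilbert space ([P], Theorem 5.1). Both limits are
equal to $\la u,v\ra$, where $u$ and $v$ are weak cluster points of these
sequences.
\end{proof}

\begin{Lem} Let $T:\K\to\K$ be an operator such that
$\lim_i\lim_j\la e_{ij},Te_{ij}\ra$ exists and is not $0$. Then the identity of
$\K$ factors through $T$.
\end{Lem}

\begin{proof} We may assume that the limit is $1$. The coefficient
$\la e_{kl},Te_{ij}\ra$ tends to $0$ when one index tends to infinity and the
other three are fixed. Restricting to subsequences of rows and columns, we may
assume that the limits
$$\gamma(i,k)=\lim_j\la e_{kj},Te_{ij}\ra,\qquad
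\gamma'(j,l)=\lim_i\la e_{il},Te_{ij}\ra$$
exist, and by Lemma 4.2 that $\lim\gamma(i,i)=\lim\gamma'(j,j)=1$. The matrices
$\gamma$ and $\gamma'$ are bounded on $\ell_2$, so their rows and columns tend
to $0$.

Fix $\eps_n>0$ with $3\sum n^4\eps_n<1$. We choose $i_1,j_1,i_2,j_2,\dots$ in
this order, each one large enough, so that the following holds. First, for all
$a$ and $c$, the numbers $\gamma(i_a,i_c)$ and $\gamma'(j_a,j_c)$ are within
$\eps_{\max(a,c)}$ of $\delta_{ac}$. Second, if $n=\max(a,b,c,d)$, then
$\la e_{i_cj_d},Te_{i_aj_b}\ra$ is within $\eps_n$ of
$$\gamma(i_a,i_c)\ \text{ if }b=d=n,\qquad
\gamma'(j_b,j_d)\ \text{ if }a=c=n>\max(b,d),$$
and of $0$ in all other cases.

Let $T':\K\to\K$ be the compression of $T$ to the rows $(i_a)$ and the columns
$(j_b)$. Let $R_{ac}$ map $e_{an}$ to $e_{cn}$ for $n\ge\max(a,c)$, and let
$C_{bd}$ map $e_{nb}$ to $e_{nd}$ for $n>\max(b,d)$, all other matrix units
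being mapped to $0$. These operators have norm one. Up to an operator of norm
at most $\sum n^4\eps_n$, the difference $T'-Id$ is equal to
$$\sum_{a,c}(\gamma(i_a,i_c)-\delta_{ac})R_{ac}
+\sum_{b,d}(\gamma'(j_b,j_d)-\delta_{bd})C_{bd}.$$
Hence $\|T'-Id\|<1$, and $T'$ is invertible.
\end{proof}

Let $\mathcal G$ be a Hilbert space. We call a bounded array $(b_{ij})$ in
$B(\mathcal G)$ {\sl essential} if, after restricting $i$ and $j$ to two
infinite sets, there are weakly null sequences $(\xi_i)$ and $(\eta_j)$ in
$\mathcal G$ such that $\lim_i\lim_j\la b_{ij}\eta_j,\xi_i\ra$ exists and is not
$0$. Passing to subsequences, we can always assume that these are Bessel
sequences, that is, images of $(e_i)$ under bounded operators.

\begin{Lem} Let $\Lambda:S_1\to S_1(\mathcal G)$ be an operator,
$\nu_{ij}=\Lambda e_{ij}$, and let $(a_{ij})$ be a bounded array in
$B(\mathcal G)$. Assume that
$\liminf_i\liminf_j\la\nu_{ij},a_{ij}\ra>0$, and that
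\begin{equation}\label{null}
\lim_i\limsup_j|a_{ij}|_p=0\quad\text{for every finite rank projection }p.
\end{equation}
Then either $(\nu_{ij})$ and $(a_{ij})$ are both essential, or
$(\nu_{ij}^t)$ and $(a_{ij}^t)$ are both essential.
\end{Lem}

\begin{proof} Let $r$ be the projection of the ultrapower $\mathcal G_\UU$ onto
$\mathcal G$. For $u\in H$, let $\nu(u)$ and $a_i$ be the operators on
$\mathcal G_\UU$ defined by the sequences $(\Lambda(u\otimes e_j))_j$ and
$(a_{ij})_j$. Testing on finite orthonormal systems shows that
$\|\nu(u)\|_1\le\|\Lambda\|\,\|u\|$. So $\nu_i=\nu(e_i)$ is a weakly null
sequence in $S_1(\mathcal G_\UU)$.

For fixed $i$ the sequence $(\nu_{ij})_j$ is weakly null, and thus
$r\nu_ir=0$. By Lemma 2.5 it is uniformly approximated in $S_1(\mathcal G)$ by
sequences of the form $(\nu_{ij}-p^\perp\nu_{ij}p^\perp)_j$, whose ranks are
bounded. It follows that $r^\perp\nu_ir^\perp=0$ and
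$\la\nu_i,a_i\ra=\lim_{j,\UU}\la\nu_{ij},a_{ij}\ra$. Passing to a subsequence,
and to transposes if necessary, we may therefore assume that
$\nu_i'=r\nu_ir^\perp$ satisfies $\la\nu_i',a_i\ra\ge3\beta>0$ for all $i$.

By Lemma 2.5 applied to $(\nu_i')$, there are finite rank projections $p\le r$
and $p'\le r^\perp$ such that $|\la p^\perp\nu_i'p'^\perp,a_i\ra|\le\beta$ for
all $i$. By \eqref{null}, $\la p\nu_i',a_i\ra\to0$. So
$\la p^\perp\nu_i'p',a_i\ra\ge\beta$ for $i$ large. Expanding this trace in an
orthonormal basis of the range of $p'$, we find a vector
$\eta\perp\mathcal G$ such that both $\|r\nu_i\eta\|$ and $\|ra_i\eta\|$ have
positive limits along a subsequence.

Let $b$ stand for $\nu$ or for $a$, and put $\xi_i=rb_i\eta\in\mathcal G$. This
sequence is weakly null, because $(\nu_i)$ is weakly null in the first case and
by \eqref{null} in the second one. If $(\eta_j)$ represents $\eta$, then
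$\eta_j\to0$ weakly along $\UU$, and
$\lim_{j,\UU}\la b_{ij}\eta_j,\xi_i\ra=\|\xi_i\|^2$ for every $i$. These amount
to countably many scalar limits, so they hold along a subsequence.
\end{proof}

\begin{proof}[Proof of Proposition 4.1] Let $P$ be a projection from $\K$ onto
$X$. We apply Proposition 3.2 with $Y=\K$, and we put $a_{ij}=Je_{ij}$, so that
$\la\Lambda e_{ij},a_{ij}\ra=1$. If $j_1,\dots,j_n$ are distinct, the operators
$\sum_{i\le n}\pm e_{ij_i}$ have norm one in $\K$. Averaging over the signs
gives $\sum_{i\le n}|a_{ij_i}|_p^2\le2\,{\rm rank}(p)\|J\|^2$, and \eqref{null}
follows. By Lemma 4.4, $(a_{ij})$ or $(a_{ij}^t)$ is essential.

From now on we use only properties (ii) and (iii) of $J$. They are preserved if
we replace $J$ by $x\mapsto(Jx)^t$ or by $x\mapsto(J(x^t))^t$, and $X$ by the
isometric complemented subspace $\{x^t;\ x\in X\}$. They are also preserved if
we restrict $J$ to subsequences of rows and columns, and \eqref{null} holds for
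any bounded $J$. So we may assume that there are Bessel sequences $(\xi_i)$ and
$(\eta_j)$ in $\HH$ with
\begin{equation}\label{lim}
\lim_i\lim_j\la a_{ij}\eta_j,\xi_i\ra>0.
\end{equation}
By (ii),
$\la a_{ij}\eta_j,\xi_i\ra=\la a_{ij}\eta_j,q^\perp\xi_i\ra
+\la a_{ij}q^\perp\eta_j,q\xi_i\ra$.
Passing to subsequences, we may thus assume that one of the two sequences lies
in $H$, and that the iterated limit in the other order exists. By Lemma 4.2 the
two limits are equal. Replacing $J$ by $x\mapsto(J(x^t))^t$ if necessary, we
may finally assume that \eqref{lim} holds with $(\xi_i)\subset H$.

Fix $j$. Since $\xi_i\in H$, the functional $a\mapsto\la a\eta_j,\xi_i\ra$ is
continuous on bounded sets for the seminorms $|\ |_k$. We approximate
$a_{1j},\dots,a_{jj}$ as in (iii), we represent $\eta_j$ by a sequence in $H$,
and we select one coordinate in a suitable set of $\UU$. This gives
$x_{ij}\in X$ for $i\le j$, and $\eta_j'\in H$, bounded independently of $i$
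and $j$, such that for all $i,k\le j$,
\begin{gather*}
|x_{ij}|_k\le|a_{ij}|_k+1/j,\qquad\|p_j(\eta_j'-\eta_j)\|\le1/j,\\
|\la x_{ij}\eta_j',\xi_i\ra-\la a_{ij}\eta_j,\xi_i\ra|\le1/j.
\end{gather*}
Let $x_{ij}=0$ for $i>j$. The bounded array $(x_{ij})$ satisfies \eqref{null}
in $B(H)$. The sequence $(\eta_j')$ is weakly null, and after restricting $j$ we
may assume that it is a Bessel sequence. Then
$\Lambda'e_{ij}=P^*(\xi_i\otimes\eta_j')$ defines an operator on $S_1$. As
$Px_{ij}=x_{ij}$, \eqref{lim} gives $\lim_i\lim_j\la\Lambda'e_{ij},x_{ij}\ra>0$.

We apply Lemma 4.4 a second time: $(\Lambda'e_{ij})$ or its transposed array is
essential. So, after a last restriction of the indices, there are Bessel
sequences $(\xi_i'')$ and $(\eta_j'')$ in $H$ such that
$$\lim_i\lim_j\la\xi_i\otimes\eta_j',PSe_{ij}\ra\ne0,$$
where $S:\K\to\K$ is one of the two operators defined by
$Se_{ij}=\xi_i''\otimes\eta_j''$ and by $Se_{ij}=\eta_j''\otimes\xi_i''$. Let
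$A:\K\to\K$ map $x$ to the matrix $(\la x\eta_j',\xi_i\ra)_{i,j}$. By Lemma 4.3
the identity of $\K$ factors through $APS$, and hence through $X$.
\end{proof}

\begin{proof}[Proof of Theorem 2.2] Let $Y$ be Lipschitz isomorphic to $\K$. By
Theorem 2.1 and Proposition 4.1, each of the spaces $Y$ and $\K$ is isomorphic
to a complemented subspace of the other. The block diagonal operators form a
complemented copy of $c_0(\K)$ in $\K$. By Pe\l czy\'nski's decomposition
method, $\K$ is isomorphic to $c_0(\K)$, and then $Y$ is isomorphic to $\K$.
\end{proof}

\section{THE SPACE $c_0\oplus\ell_2$. FINAL REMARKS}

Theorem 2.1 also applies to proper complemented subspaces of $\K$, for which
Proposition 3.2 gives more information on the dual space.

\begin{Cor} Every Banach space which is Lipschitz isomorphic to
$c_0\oplus\ell_2$ is linearly isomorphic to $c_0\oplus\ell_2$.
\end{Cor}

\begin{proof} Let $X$ be the complemented subspace of $\K$ formed by the
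matrices supported on the diagonal and the first row. It is isomorphic to
$c_0\oplus\ell_2$. Let $Y$ be Lipschitz isomorphic to $X$. By (ii) and (iii) in
Proposition 3.2, $J$ takes its values in
$$\{a\in B(\HH);\ qa=0\text{ and }a^te_i\in\mathbb Re_i\text{ for }i\ge2\}.$$
This subspace is weak$^*$ closed, with a predual isomorphic to
$\ell_1\oplus\HH$. By (i), the separable space $Y^*$ is isomorphic to a
complemented subspace of $\ell_1\oplus\ell_2$. By [E-W], $Y^*=E\oplus F$, where
$F$ is isomorphic to a Hilbert space and $E$ is finite dimensional or
isomorphic to $\ell_1$. Being reflexive, $F$ is weak$^*$ closed, so $F=Z^\perp$
for a closed subspace $Z$ of $Y$. Then $Y/Z$ is isomorphic to a Hilbert space,
and $Z^*$ is isomorphic to $E$.

If $Z$ were finite dimensional, $c_0$ would Lipschitz embed into a Hilbert
space, which is impossible by differentiation ([H-M]). So $Z$ is an infinite
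dimensional separable $\mathcal L^\infty$ space. By Theorem 2.1 it is
isomorphic to a subspace of $\K$, and such a subspace is an $M$-ideal in its
bidual ([H-W-W], Chapter III). A separable infinite dimensional
$\mathcal L^\infty$ space with this property is isomorphic to $c_0$ ([G-L]). By
Sobczyk's theorem, $Y$ is isomorphic to $c_0\oplus Y/Z$. Finally $Y/Z$ is
infinite dimensional, since $c_0\oplus\ell_2$ is not Lipschitz isomorphic to
$c_0$ ([G-K-L1], Theorem 2.2).
\end{proof}

\begin{Rem} 1) As a real Banach space, the space of compact operators on the
complex space $\ell_2$ is isomorphic to $\K\oplus\K$, hence to $\K$. So Theorem
2.2 applies to it, and provides a real linear isomorphism.

\smallskip
2) Theorem 2.1 does not say that two Lipschitz isomorphic complemented
subspaces of $\K$ are isomorphic. We do not know whether this is always the
case.
\end{Rem}

\bigskip
\centerline{REFERENCES}
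\bigskip
{\parindent=0pt \parskip=\medskipamount

[Ak] C.A. AKEMANN, The dual space of an operator algebra, {\sl Trans. Amer.
Math. Soc.}, 126 (1967), 286-302.

[Ar] J. ARAZY, A remark on complemented subspaces of unitary matrix spaces,
{\sl Proc. Amer. Math. Soc.}, 79 (1980), 601-608.

[Arv] W. ARVESON, Notes on extensions of $C^*$-algebras, {\sl Duke Math. J.},
44 (1977), 329-355.

[B-J-L-P-S] S. BATES, W.B. JOHNSON, J. LINDENSTRAUSS, D. PREISS,
G. SCHECHTMAN, Affine approximation of Lipschitz functions and nonlinear
quotients, {\sl Geom. Funct. Anal.}, 9 (1999), 1092-1127.

[Ba-L] F.P. BAUDIER, G. LANCIEN, Asymptotic and nonlinear geometries of Banach
spaces and their interactions, arXiv:2512.00817.

[Be] G. BENNETT, Schur multipliers, {\sl Duke Math. J.}, 44 (1977), 603-639.

[B-L] Y. BENYAMINI, J. LINDENSTRAUSS, Geometric nonlinear functional analysis,
Vol. 1, {\sl Amer. Math. Soc. Colloquium Publications}, 48 (2000).

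[D-L] A. DALET, G. LANCIEN, Some properties of coarse Lipschitz maps between
Banach spaces, arXiv:1612.01364.

[E-W] I.S. EDELSTEIN, P. WOJTASZCZYK, On projections and unconditional bases in
direct sums of Banach spaces, {\sl Studia Math.}, 56 (1976), 263-276.

[G-K-L1] G. GODEFROY, N.J. KALTON, G. LANCIEN, Subspaces of $c_0(\mathbb N)$
and Lipschitz isomorphisms, {\sl Geom. Funct. Anal.}, 10 (2000), 798-820.

[G-K-L2] G. GODEFROY, N.J. KALTON, G. LANCIEN, Szlenk indices and uniform
homeomorphisms, {\sl Trans. Amer. Math. Soc.}, 353 (2001), 3895-3918.

[G-L] G. GODEFROY, D. LI, Some natural families of $M$-ideals, {\sl Math.
Scand.}, 66 (1990), 249-263.

[H-W-W] P. HARMAND, D. WERNER, W. WERNER, $M$-ideals in Banach spaces and
Banach algebras, {\sl Lecture Notes in Mathematics}, 1547 (1993).

[H-M] S. HEINRICH, P. MANKIEWICZ, Applications of ultrapowers to the uniform
and Lipschitz classification of Banach spaces, {\sl Studia Math.}, 73 (1982),
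225-251.

[J-L-P-S] W.B. JOHNSON, J. LINDENSTRAUSS, D. PREISS, G. SCHECHTMAN, Almost
Fr\'echet differentiability of Lipschitz mappings between infinite-dimensional
Banach spaces, {\sl Proc. London Math. Soc.}, 84 (2002), 711-746.

[Li] J. LINDENSTRAUSS, On nonlinear projections in Banach spaces, {\sl Michigan
Math. J.}, 11 (1964), 263-287.

[O1] OPENAI, Lipschitz equivalent separable Banach spaces need not be linearly
isomorphic, {\sl preprint} (2026), github.com/openai/math.

[O2] OPENAI, Bi-Lipschitz absorption of $c_0$ without a linear copy of $c_0$,
{\sl preprint} (2026), github.com/openai/math.

[P] G. PISIER, Similarity problems and completely bounded maps, second edition,
{\sl Lecture Notes in Mathematics}, 1618 (2001).

[T] R. TANAKA, Nonisomorphic separable Banach spaces at Lipschitz distance one,
arXiv:2611.06493.

}
\end{document}
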